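\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dev}{dev}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\hn}{\hat\nabla}
\newcommand{\hD}{\hat D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bg}{\mathbf g}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}

\begin{document}

\title[Spacetime positive mass theorem with $C^0$ ends]{Spacetime positive mass theorem with $C^0$ arbitrary ends and limits of the dominant energy condition}
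\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the spacetime positive mass theorem $E\ge |P|$ for spin initial data sets of dimension $n\ge3$ whose metric is only continuous, both on the asymptotically flat end and on the remaining arbitrary ends. The dominant energy condition is imposed through smooth approximations with bounded mean curvature. If $E=0$, the data set is a spacelike graph in Minkowski space. We also prove a Lorentzian counterpart of Gromov's $C^0$ limit theorem: the dominant energy condition passes to smooth limits of spacetime metrics converging in $C^{0,\alpha}$ for some $\alpha>0$. No derivative bound and no gauge condition is needed.
\end{abstract}

\maketitle

\section{Introduction}

How much regularity does the positivity of gravitational energy require? An initial data set $(M^n,g,k)$ has energy and momentum densities
\[
\mu=\tfrac12\big(R-|k|^2+(\tr k)^2\big),\qquad J=\Div\pi,\qquad \pi=k-(\tr k)g,
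\]
and it satisfies the dominant energy condition (DEC) if $\mu\ge|J|$. For smooth asymptotically flat data the DEC implies that the ADM energy and momentum obey $E\ge|P|$. This is the positive mass theorem of Schoen-Yau \cite{SY}, Witten \cite{W1} and Eichmair-Huang-Lee-Schoen \cite{EHLS}.

Only one end needs to be asymptotically flat. For $k=0$ and $n\le 7$ this is due to Lesourd-Unger-Yau \cite{LUY}, Lee-Lesourd-Unger \cite{LLU} and Zhu \cite{Zh}. For general $k$ it was proved on spin manifolds by Cecchini-Lesourd-Zeidler \cite{CeLZ}; see also Tsang \cite{Ts}. Chu-Lee-Zhu \cite{CLZ} proposed to extend the theory to continuous metrics with arbitrary ends. They treated $k=0$ and $W^{1,p}_\loc$ metrics, $p>n$, that are smooth off a small closed set disjoint from the distinguished end.

Continuous metrics are natural here because of Gromov's theorem \cite{Gr}, reproved by Bamler \cite{Ba}, that scalar curvature lower bounds survive uniform convergence. For $k=0$, positive mass theorems for continuous metrics were obtained by Mazurowski-Yao \cite{MY} on $\R^3$ and by Burkhardt-Guim \cite{BG2} near the Euclidean metric; see also \cite{AFNP,GH}. For $k\ne0$ the results we know of control the first derivatives of the metric. Shibuya \cite{Sh}, following Lee-LeFloch \cite{LL}, works with $W^{1,n}_\loc$ metrics on spin manifolds. Weak limits of spacetimes were studied by Burnett \cite{Bu}, and Green-Wald \cite{GW} showed that the weak energy condition passes to the limit when first derivatives stay bounded. Much finer descriptions of vacuum limits are known in particular gauges \cite{HL,LR}.

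In this paper we remove the first derivatives from both problems. Throughout, $n\ge3$.

\begin{defn}\label{d1}
Let $g$ be a continuous Riemannian metric and $k$ a distributional symmetric $2$-tensor on $M$. An admissible approximation of $(g,k)$ is a sequence of smooth data $(g_i,k_i)$ on $M$ such that
\begin{enumerate}
\item[(c1)] $g_i\to g$ locally uniformly and $k_i\to k$ as distributions;
\item[(c2)] $(|J_i|-\mu_i)_+\to0$ in $L^{n/2}_\loc$;
\item[(c3)] the functions $\tr_{g_i}k_i$ are locally uniformly bounded.
\end{enumerate}
\end{defn}

\begin{defn}\label{d2}
Let $M$ be connected and without boundary, let $g$ be continuous and complete, and let $\mathcal E$ be an end of $M$ identified with $\{|x|>1\}\subset\R^n$. We call $(M,g,k,\mathcal E)$ an asymptotically flat DEC data set with $C^0$ arbitrary ends if, for some $C$ and some $\tau>\frac{n-2}2$,
\begin{enumerate}
\item[(i)] $h=g-\delta$ satisfies $|h|\le C|x|^{-\tau}$ on $\mathcal E$;
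\item[(ii)] $(g,k)$ has an admissible approximation such that, on each compact subset of $\mathcal E$, $|\tr_{g_i}k_i|\le C|x|^{-1-\tau}$ for large $i$.
\end{enumerate}
\end{defn}

As in Burkhardt-Guim \cite{BG1}, we give meaning to the ADM fluxes by averaging them. A \emph{cutoff} is a smooth, radial, nonincreasing, compactly supported function $\phi$ on $\R^n$ that equals $1$ near $0$. Put $\phi_r=\phi(\cdot/r)$, $c_n=(n-1)|\mathbb S^{n-1}|$ and
\[
\la Lh,\phi\ra=\int(h_{ab}\,\de_a\de_b\phi-h_{aa}\,\de_b\de_b\phi)\,dx .
\]

\begin{defn}
For large $r$, set
\[
E_\phi(r)=\frac{\la Lh,\phi_r\ra}{2c_n},\qquad
P_\phi(r)_a=-\frac1{c_n}\int(k_{ab}-k_{cc}\delta_{ab})\,\de_b\phi_r\,dx .
\]
The energy $E$ and momentum $P$ of $\mathcal E$, in the given chart, are the limits of these quantities as $r\to\infty$.
\end{defn}

For smooth asymptotically flat data these are the ADM quantities. Our first result is the following.

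\begin{thm}\label{main}
Let $(M,g,k,\mathcal E)$ be an asymptotically flat DEC data set with $C^0$ arbitrary ends, and let $M$ be spin. Then either $\limsup_{r\to\infty}E_\phi(r)=+\infty$ for every cutoff $\phi$, or $E$ and $P$ exist, are finite, do not depend on $\phi$, and satisfy
\[
E\ge|P| .
\]
\end{thm}

\begin{thm}\label{rigid}
In Theorem \ref{main}, suppose that $E=0$. Then there is a locally bi-Lipschitz homeomorphism $\Xi$ from $M$ onto an entire spacelike graph in Minkowski space $(\R^{1+n},\eta)$ such that $\Xi^*\eta=g$ and $k$ is the second fundamental form. The graph is of class $W^{2,p}_\loc$ for all $p<\infty$.
\end{thm}

Orientable $3$-manifolds are spin, so the physical dimension is covered. The next theorem shows that Definition \ref{d1} is consistent with the classical DEC.

\begin{thm}\label{closure}
Let $(g_i,k_i)$ be smooth data satisfying (c2) and (c3), and let $g_i$ converge locally uniformly to a smooth metric $g$. Then $k_i$ is bounded in $L^{3/2}_\loc$. Every weak subsequential limit $k$ lies in $L^2_\loc$ and satisfies
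\begin{equation}\label{wdec}
\int w^2\big(R-|k|^2+(\tr k)^2\big)-2\la\pi,\nabla(w^2v)\ra\,dV_g\ge0
\end{equation}
for all $w\in C_c^\infty$ and all smooth unit vector fields $v$ defined near the support of $w$. In particular $\mu\ge|J|$ wherever $k$ is $C^1$.
\end{thm}

Condition (c3) cannot be omitted (Remark \ref{sharp}). For spacetimes, however, no condition on any slicing is needed. Recall that a Lorentzian metric satisfies the DEC if its Einstein tensor has $\mathbf G(U,V)\ge0$ for all causal $U,V$ in the same half of the light cone.

\begin{thm}\label{spacetime}
Let $\bg_i$ and $\bg$ be smooth Lorentzian metrics on an $(n+1)$-manifold, with $\bg_i\to\bg$ in $C^{0,\alpha}_\loc$ for some $\alpha>0$. If every $\bg_i$ satisfies the DEC, then so does $\bg$.
\end{thm}

\begin{rem}
The metrics of \cite{CLZ} have nonnegative distributional scalar curvature by \cite[Lemma 2.7]{JSZ}. By Friedrichs' commutator lemma, mollification gives an admissible approximation with $k_i=0$. On spin manifolds our theorems therefore contain the mass inequality and the isometry statement of \cite{CLZ}. The isometry is obtained for $p=\infty$ without the bounded geometry assumption, as was expected there.
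\end{rem}

We do not treat non-spin manifolds in Theorem \ref{main}, the case $E=|P|>0$, or changes of the chart at infinity. We do not know whether Theorem \ref{spacetime} holds for $\alpha=0$.

Two difficulties separate these results from the earlier ones. First, we know of no smoothing flow that preserves the DEC, so the Ricci flow method of \cite{Ba,BG2} is not available. Second, Witten's argument needs a spinor of finite energy that is nearly constant at infinity. The spin connections of the $g_i$ are not bounded in any Lebesgue space, so constant spinors will not do.

Our strategy is to produce good spinors by index theory. We add to the Dirac operator a potential that confines it to a ball. This is a version of Witten's deformation \cite{W2}; potentials of this kind were used for scalar curvature in \cite{CZ,WXY}. An element of the kernel nearly attains equality in Kato's inequality. It therefore defines an orthonormal frame whose connection is bounded in a weighted $L^2$ norm by an ADM average, up to an error quadratic in $\|h\|_\infty$ (Proposition \ref{frame}). Patched together, these frames replace the constant spinors. For Theorem \ref{spacetime}, the same estimate controls the lapse of a maximal foliation.

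\medskip

Section 2 constructs the frames. Theorem \ref{main} is proved in Section 3 and Theorem \ref{rigid} in Section 4. Section 5 contains the proofs of Theorems \ref{closure} and \ref{spacetime}.

\section{A local version of the positive mass theorem}

All data in this section are smooth. Put
\[
\kappa=(\tr k)^2+(|J|-\mu)_+,\qquad \mm=|k|^2+|\mu|+|J| .
\]
The definition of $\mu$ gives
\begin{equation}\label{mR}
R\ge-2\kappa,\qquad \mm\le R+3\kappa .
\end{equation}
Data on a closed coordinate ball are called \emph{$\e$-small} if $|g-\delta|\le\e$ and $\|\kappa\|_{L^{n/2}}\le\e$. This condition is scale invariant. Below, $\e\le\e_0$, where $\e_0(n)$ is small.

Let $\CC$ be the real Clifford algebra with generators $\ve_1,\dots,\ve_n$, $\ve_a^2=-1$, in which the monomials are orthonormal. We use the spinor bundle $\mathcal S=P_{\rm Spin}\times_{{\rm Spin}(n)}\CC$, with Clifford multiplication $c$ on the left and Dirac operator $D$. Multiplication by $\CC$ on the right is parallel, and so is the parity operator $\sigma$. Define
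\[
\hn_Y=\nabla_Y+\tfrac12c(k(Y))\sigma,\qquad \hD=D-\tfrac12(\tr k)\sigma,\qquad
\la X_\psi,Y\ra=\la c(Y)\sigma\psi,\psi\ra .
\]
Then $|X_\psi|\le|\psi|^2$, and the pairing $\la\sigma\psi,\xi\ra$ is $\hn$-parallel. For a compactly supported Lipschitz function $\phi$, Witten's identity \cite{W1,PT} reads
\begin{equation}\label{W}
\int\phi\Big(|\hn\psi|^2-|\hD\psi|^2+\tfrac12\mu|\psi|^2+\tfrac12J(X_\psi)\Big)=\BB_\phi(\psi,\psi),
\end{equation}
where
\[
\BB_\phi(\psi,\xi)=-\int\la\hn_{\nabla\phi}\psi+c(\nabla\phi)\hD\psi,\xi\ra
\]
is a symmetric bilinear form. The case $k=0$ is the Lichnerowicz formula. Direct differentiation gives
\begin{equation}\label{KID}
\big|\,d|\psi|^2+k(X_\psi,\cdot)\big|+\big|\nabla X_\psi+|\psi|^2k\big|\le C|\psi||\hn\psi| .
\end{equation}
On an $\e$-small unit ball, apply \eqref{W} and the Lichnerowicz formula to a cut-off spinor, and absorb the term with $\kappa$ by the Kato and Sobolev inequalities. This gives
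\begin{equation}\label{cacc}
\int_{B_{1/2}}\big(|\nabla\xi|^2+|\hn\xi|^2\big)+\|\xi\|^2_{L^{\frac{2n}{n-2}}(B_{1/2})}\le C\int_{B_1}\big(|\hD\xi|^2+|\xi|^2\big).
\end{equation}

Right multiplication by $\ve_1\ve_2$ is an orthogonal complex structure $I$ commuting with $\hD$. On a complete manifold $\hD$ is essentially self-adjoint, whatever the growth of $k$ \cite{Ch}. Hence for $\lambda>0$ and $\Upsilon\in L^2$ the equation $(\hD+\lambda I)\xi=\Upsilon$ has an $L^2$ solution, and
\begin{equation}\label{res}
\|\hD\xi\|^2+\lambda^2\|\xi\|^2=\|\Upsilon\|^2,\qquad \lambda\|\xi\|^2=\int\la\Upsilon,I\xi\ra .
\end{equation}

A spin frame $\Phi$ is a unit section of $\mathcal S$. A \emph{weighted frame} is a smooth section $\Theta=\beta\Phi$, where $0\le\beta\le1$ and $\Phi$ is a spin frame on $\{\beta>0\}$. If $\omega$ is the spin connection form of $\Phi$, then
\[
\nabla\Theta=\Phi(d\beta+\beta\omega),\qquad|\nabla\Theta|^2=|d\beta|^2+\beta^2|\omega|^2 .
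\]
Let $\Pi:\CC\to\CC$ be the nearest point projection to ${\rm Spin}(n)$, multiplied by a function of the distance to ${\rm Spin}(n)$ that equals $1$ near $0$ and has small support. It is smooth, equivariant and Lipschitz, and it fixes $0$ and $\pm1$. So $\Pi$ turns any spinor into a weighted frame, with $|\nabla\Pi(\psi)|\le C|\nabla\psi|$ and $|\Pi(\psi)|\le C|\psi|$.

In coordinates we trivialize $\mathcal S$ by the frame $e_a=(g^{-1/2})_{ab}\de_b$, and we write $\dev\Theta=\min_\pm|\Theta\mp1|$. Finally, on $B_1$ put
\[
\varphi=(1-|x|^2)^{-1},\qquad G=e^{-\varphi},\qquad\rho=G^2,\qquad F=\de\varphi=2\varphi^2x .
\]
The main result of this section is the following estimate.

\begin{prop}[Almost parallel frame]\label{frame}
There is $C_0(n)$ with the following property. For $\e$-small data on $\bar B_1$, set $h=g-\delta$ and
\[
\mathsf e=\la Lh,\rho\ra+C_0\big(\|h\|_\infty^2+\|\kappa\|_{L^{n/2}}\big).
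\]
Then $\|h\|_\infty^2+\|\kappa\|_{L^{n/2}}\le\mathsf e\le C\e$, and there is a weighted frame $\Theta$ with
\begin{equation}\label{fe}
\int_{B_{1/2}}|\nabla\Theta|^2+\mm|\Theta|^2+(\dev\Theta)^2\le C\mathsf e .
\end{equation}
\end{prop}

\begin{proof}
The operators $\bar c_b\Psi=\sigma(\Psi)\ve_b$ are parallel symmetric involutions. They anticommute with each other and with $c_a=c(e_a)$. For a matrix $M$ let
\[
\mathcal T(M)=M_{ab}c_a\bar c_b+\tr M .
\]
This operator is symmetric and $\la\mathcal T(M)1,1\ra=0$. If $M$ is diagonal, it multiplies the monomial $\ve_{a_1}\cdots\ve_{a_p}$ by $2\sum_j M_{a_ja_j}$. For a Lipschitz vector function $F'$, the operator $B=D+F'_b\bar c_b$ is symmetric and odd. With $M_{ab}=e_a(F'_b)$, the Lichnerowicz formula gives
\begin{equation}\label{B2}
\|B\Psi\|^2=\int|\nabla\Psi|^2+\big(\tfrac14R+|F'|^2-\tr M\big)|\Psi|^2+\la\mathcal T(M)\Psi,\Psi\ra .
\end{equation}

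Extend $g$ smoothly to $\R^n$, Euclidean outside $B_2$. Take $F'=\min(2\varphi^2,T)\,x$ in $B_1$ and $F'=Tx$ outside. Regard $B$ as a map from even spinors in $\{\Psi\in H^1:|x|\Psi\in L^2\}$ to odd spinors in $L^2$. It is Fredholm. A compactly supported homotopy of the coefficients joins it to the operator with $g=\delta$ and $F'=Tx$. The square of that operator is $-\Delta+T^2|x|^2+T(2p-n)$ in degree $p$, so the index is $1$.

Thus $B$ has an even kernel element of unit norm. Since $|\de F'|\le C(1+|F'|^{3/2})$, formula \eqref{B2} bounds $\int|\nabla\Psi|^2+|F'|^2|\Psi|^2$ independently of $T$. Let $T\to\infty$. By Rellich's theorem and Fatou's lemma we obtain an even spinor $\Psi\ne0$ supported in $\bar B_1$, with $\nabla\Psi$ and $|F|\Psi$ in $L^2$, for which the right side of \eqref{B2} with $F'=F$ is nonpositive.

Write $\e'=\|h\|_\infty$ and $f=|\Psi|$, and let $\Psi^\perp$ be the component of $\Psi$ orthogonal to $1$. We have $\de F\ge2\delta$ and $|M-\de F|\le C\e'\varphi^3$. Therefore
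\[
\la\mathcal T(M)\Psi,\Psi\ra\ge4|\Psi^\perp|^2-C\e'\varphi^3f|\Psi^\perp|\ge2|\Psi^\perp|^2-qf^2,
\]
where $q=C\min(\e'\varphi^3,\e'^2\varphi^6)$. Hence
\begin{equation}\label{sum}
\int\Big(|\nabla\Psi|^2-|\nabla f|^2+\tfrac14Rf^2+2|\Psi^\perp|^2\Big)dV_g+\mathcal Q(f)\le0,
\end{equation}
where $\mathcal Q(f)=\int\big(|\nabla f|^2+(|F|^2-\tr M-q)f^2\big)dV_g$.

We compare $\mathcal Q$ with
\[
\mathcal Q_0(f)=\int|\de f|^2+(|F|^2-\Div F)f^2\,dx=\int|\de f+Ff|^2\,dx
\]
in the norm $\|f\|_*^2=\int_{B_1}|\de f|^2+(1+|F|^2)f^2$. The kernel of $\mathcal Q_0$ is spanned by $G$. The space defined by $\|\cdot\|_*$ embeds compactly in $L^2$, so $\mathcal Q_0\ge c\|\cdot\|_*^2$ on the $L^2$-orthogonal complement of $G$. The bilinear form $\mathcal Q-\mathcal Q_0$ has norm at most $C\e'$. Moreover $\int qG^2\le C\e'^2$ and $\de^2\rho=(4F\otimes F-2\de F)\rho$. Expanding $g^{-1}$, $g^{-1/2}$ and $dV_g$ to first order in $h$, we get
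\begin{align*}
\mathcal Q(G)&=\int\rho\Big(\tfrac12\la h,\de F\ra-h(F,F)+\tfrac12(\tr h)(2|F|^2-\Div F)\Big)dx+O(\e'^2)\\
&=-\tfrac14\la Lh,\rho\ra+O(\e'^2).
\end{align*}
Normalize $\Psi$ so that $f=G+f'$ with $f'\perp G$. Then
\[
\mathcal Q(f)\ge-\tfrac14\la Lh,\rho\ra+\tfrac c2\|f'\|_*^2-C\e'^2 .
\]
By \eqref{mR} and the Sobolev inequality, $\int R_-f^2\le C\|\kappa\|_{L^{n/2}}(1+\|f'\|_*^2)$. So \eqref{sum} becomes
\begin{multline*}
\int\Big(|\nabla\Psi|^2-|\nabla f|^2+\tfrac14R_+f^2+2|\Psi^\perp|^2\Big)+\tfrac c4\|f'\|_*^2\\
\le\tfrac14\la Lh,\rho\ra+C\big(\e'^2+\|\kappa\|_{L^{n/2}}\big).
\end{multline*}
The left side is nonnegative by Kato's inequality. This gives the lower bound for $\mathsf e$ when $C_0$ is large, and the upper bound is clear. Finally,
\begin{gather*}
G^2|\nabla(\Psi/G)|^2=|\nabla\Psi|^2-|\nabla f|^2+G^2|\nabla(f'/G)|^2,\\
G\dev(\Psi/G)\le2|\Psi^\perp|+|f'| .
\end{gather*}
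With \eqref{mR}, these show that $\Theta=\Pi(\Psi/G)$ satisfies \eqref{fe}.
\end{proof}

Estimate \eqref{fe} says nothing about $k$ where $\Theta$ vanishes. To remedy this we use Adams' trace inequality \cite[Section 1.4]{Ma}: if a measure $\nu$ on a fixed ball $B$ satisfies $\nu(B_t(y))\le At^{n-2+s}$ for all balls and some $s>0$, then
\begin{equation}\label{adams}
\int w^2d\nu\le CA\|w\|_{H^1(B)}^2 .
\end{equation}

\begin{lma}\label{morrey}
Consider $\e$-small data on $\bar B_1$ and a ball with $B_{10t}(x)\subset B_1$.
\begin{enumerate}
\item[(i)] $\int_{B_t(x)}|k|^{3/2}\le C\e^{3/4}t^{n-3/2}$, and hence $\int_{B_t(x)}|k|\le C\e^{1/2}t^{n-1}$.
\item[(ii)] $\int_{B_{1/20}}|k||\xi|^2\le C\e^{1/2}\int_{B_1}(|\hn\xi|^2+|\xi|^2)$ for every spinor $\xi$.
\item[(iii)] If $\kappa=0$ and $\|g-\delta\|_{C^{0,\gamma}}\le\e\le\e_0(n,\gamma)$, then $\int_{B_t(x)}\mm\le C\e t^{n-2+\gamma}$.
\end{enumerate}
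\end{lma}

\begin{proof}
Let $A$ be the supremum of $t^{3/2-n}\int_{B_t(x)}|k|^{3/2}$ over all such balls. It is finite because the data are smooth. Rescale $B_{2t}(x)$ to $B_1$, and take $\Theta=\beta\Phi$ from Proposition \ref{frame}. Then $\|1-\beta\|_{H^1(B_{1/2})}^2\le C\e$. Since $1\le2\beta^2+2(1-\beta)^2$, H\"older's inequality and \eqref{adams} give
\[
\int_{B_{1/2}}|k|^{3/2}\le C\Big(\int_{B_{1/2}}\beta^2|k|^2\Big)^{3/4}+CA\e\le C\e^{3/4}+CA\e .
\]
Thus $A\le C\e^{3/4}+CA\e$, which proves (i). Part (ii) follows from (i), from \eqref{adams} with $w=|\xi|$, and from \eqref{cacc}.

For (iii), let $A$ be the supremum of $t^{2-n-\gamma}\int_{B_t(x)}\mm$. Change coordinates linearly so that $g(x)=\delta$, and apply Proposition \ref{frame} on the ball of radius $3t$. Now $\mathsf e\le C\e t^\gamma$, and the same splitting gives $A\le C\e+CA\e$.
\end{proof}

After an affine change of coordinates, a sequence satisfying (c2) and (c3) with $g_i\to g$ locally uniformly is $\e_0$-small on a fixed ball around any given point, for large $i$. Hence $k_i$ is bounded in $L^{3/2}_\loc$.

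\begin{lma}[Patching]\label{patch}
Let $U\subset\R^n$ be a ball or an annulus, covered by finitely many balls $B^j$ of radii $r_j$. Assume that the $10B^j$ have bounded overlap, that each $2B^j\cap U$ is connected, and that $r_j\le2r_l$ whenever $j\sim l$, meaning $2B^j\cap2B^l\ne\emptyset$. Let $g$ be comparable to $\delta$, and let $\Theta_j$ be weighted frames with
\[
\int_{10B^j}|\nabla\Theta_j|^2+\mm|\Theta_j|^2+r_j^{-2}(\dev\Theta_j)^2\le r_j^{n-2}\mathsf e_j .
\]
If all $\mathsf e_j$ are small, there is a weighted frame $\Theta$ on $U$ for which the same integral over $B^j\cap U$ is at most $C\sum_{l\sim j}r_l^{n-2}\mathsf e_l$.
\end{lma}

\begin{proof}
Let $j\sim l$. Take averages over the convex set $10B^j\cap10B^l$, which contains $2B^j\cup2B^l$. The function $u=\la\Theta_j,\Theta_l\ra$ satisfies
\[
|du|\le|\nabla\Theta_j|+|\nabla\Theta_l|,\qquad 0\le1-|u|\le\dev\Theta_j+\dev\Theta_l .
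\]
By the Poincar\'e inequality, $\fint|u-s_{jl}|^2\le C(\mathsf e_j+\mathsf e_l)$ for a sign $s_{jl}$. It follows that
\begin{equation}\label{sign}
\fint|\Theta_j-s_{jl}\Theta_l|^2\le C(\mathsf e_j+\mathsf e_l).
\end{equation}
If $2B^j$, $2B^l$ and $2B^m$ have a common point, the three estimates \eqref{sign} all hold on $2B^j$, so $s_{jl}s_{lm}s_{mj}=1$. The signs therefore define a double cover of $U$, which is trivial because $U$ is simply connected. After changing the signs of some $\Theta_j$, we have $s_{jl}=1$ whenever $2B^j\cap2B^l\cap U\neq\emptyset$.

Let $\chi_l$ be a partition of unity on $U$, supported in $2B^l$, with $|\nabla\chi_l|\le C/r_l$. On $B^j$,
\[
\nabla\sum\chi_l\Theta_l=\sum\chi_l\nabla\Theta_l+\sum d\chi_l\otimes(\Theta_l-\Theta_j).
\]
So $\Theta=\Pi(\sum\chi_l\Theta_l)$ has the required property.
\end{proof}

\section{Positive mass theorem for continuous data: the inequality}

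In this section we prove Theorem \ref{main}. We assume that $E_\phi(r)$ is bounded above as $r\to\infty$ for one cutoff $\phi$. We fix an approximation as in Definition \ref{d2}. By changing $g_i$ outside compact sets that exhaust $M$, we may assume that each $g_i$ is complete.

We first construct frames of finite energy on the end. Write $h_i=g_i-\delta$.

\begin{prop}[Frames on the end]\label{end}
There are radii $R_0$ and $R_i\to\infty$, weighted frames $\Theta_i$ for $g_i$ on $\{R_0<|x|<R_i\}$, and a bounded function $\mathsf t(r)$ tending to $0$ as $r\to\infty$, such that for all large $i$ and all $r\ge R_0$,
\begin{equation}\label{tail}
\int_{r<|x|<R_i}|\nabla\Theta_i|^2+\mm_i|\Theta_i|^2+\frac{(\dev\Theta_i)^2+|h_i|^2}{|x|^2}\le\mathsf t(r).
\end{equation}
Moreover $(g_i,k_i)$ is $\e_0$-small on $B_{|x|/2}(x)$ for $R_0\le|x|\le R_i$.
\end{prop}

\begin{proof}
Put $\rho_x(y)=\rho(4(y-x)/|x|)$ and
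\[
\mathsf E(x)=\la Lh,\rho_x\ra+C_1|x|^{n-2-2\tau}.
\]
Let $C_1$ and $R_0$ be large, and fix $|x|\ge R_0$. For large $i$, Proposition \ref{frame} applies to $(g_i,k_i)$ on $B_{|x|/4}(x)$. There $\|h_i\|_\infty^2+\|\kappa_i\|_{L^{n/2}}\le C|x|^{-2\tau}$, so the number $\mathsf e$ satisfies
\[
0\le(|x|/4)^{n-2}\mathsf e\le\mathsf E(x)\le C|x|^{n-2-\tau}.
\]
By scale and rotation invariance, $\int_{|x|<b}\rho_x(y)|x|^{-n}dx=c_0\phi^*(y/b)$ for a cutoff $\phi^*$ and a constant $c_0>0$. Therefore
\[
\int_{R_0<|x|<b}\mathsf E(x)\,\frac{dx}{|x|^n}=2c_nc_0\,E_{\phi^*}(b)+O(1).
\]
Suppose that this integral diverges as $b\to\infty$. Then $E_{\phi^*}(b)\to\infty$. Regard cutoffs as functions of the radius. Then
\[
\int\phi_{rt}\,d\phi^*(t)=\int\phi^*_{rt}\,d\phi(t),
\]
since at the point $y$ both sides equal $-\iint1_{\{rtt'>|y|\}}\,d\phi(t')\,d\phi^*(t)$. So an average of $E_\phi(rt)$ equals an average of $E_{\phi^*}(rt)$, with $t$ in a fixed compact subset of $(0,\infty)$. This contradicts the upper bound on $E_\phi$.

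Hence $\mathsf E(x)|x|^{-n}$ is integrable. Divide $\{|x|>R_0\}$ into cells of diameter at most $|x|/1000$ and volume at least $c|x|^n$. In each cell pick a point $x_j$ at which $\mathsf E$ does not exceed its mean. Then $\sum\mathsf E(x_j)<\infty$. Apply Lemma \ref{patch} to the balls $B^j=B_{|x_j|/80}(x_j)$ and the frames of Proposition \ref{frame}. Only finitely many balls are needed for a given annulus, so it suffices to let $R_i\to\infty$ slowly.
\end{proof}

Fix a unit vector $v=v^a\ve_a$, and a function $0\le\chi\le1$ on the end that vanishes for $|x|\le2R_0$ and equals $1$ for $|x|\ge3R_0$. Put
\[
\psi_i^0=\chi\,\Theta_i(1+v),
\]
extended by zero to the rest of $M$. By \eqref{tail}, $\hn\psi^0_i$ is bounded in $L^2$. The next proposition identifies its boundary term.

\begin{prop}[Boundary term]\label{bdry}
For every cutoff $\phi$ there are $c,C>0$ such that, for large $r$,
\[
\limsup_{i\to\infty}\big|\BB_{\phi_r}(\psi_i^0,\psi_i^0)-c_n\big(E_\phi(r)+v\cdot P_\phi(r)\big)\big|\le C\mathsf t(cr).
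\]
The limits $E$ and $P$ exist, are finite, and do not depend on $\phi$.
\end{prop}

\begin{proof}
We drop the index $i$ and write $\phi$ for $\phi_r$. The symbol $\approx$ means equality up to $C\mathsf t(cr)$. Let $\Theta=\beta\Phi$, and let $f_a=f_a^b\de_b$ be the orthonormal frame of $\Phi$. Then
\[
1-\beta+\beta|f_a-\de_a|\le C(\dev\Theta+|h|),\qquad |d\beta|+\beta|\Div f_a|\le C|\nabla\Theta| .
\]
In this frame $\psi^0=\beta(1+v)$, so $|\psi^0|^2=2\beta^2$ and $X_{\psi^0}=2\beta^2v^af_a$. Left multiplication by an element of degree $2$ or $4$ sends $1+v$ to a vector orthogonal to $1+v$. So only scalar parts contribute to $\la\nabla_{f_a}\psi^0+c(f_a)D\psi^0,\psi^0\ra$, and this quantity equals $-\beta^2\Div f_a$. Thus
\begin{equation}\label{Bpsi}
\BB_\phi(\psi^0,\psi^0)=\int\beta^2f_a(\phi)\Div f_a\,dV-\int\beta^2\pi(\nabla\phi,v^af_a)\,dV .
\end{equation}

We have $|\de\phi|\le C/|x|$ and $|\de^2\phi|\le C/|x|^2$. By \eqref{tail} and the Cauchy-Schwarz inequality, the first integral is
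\begin{align*}
&\approx\int\beta^2\de_a\phi\,\Div f_a\,dV
=-\int\big(\beta^2f_a^b\de_a\de_b\phi+\de_a\phi\,f_a(\beta^2)\big)dV\\
&\approx-\int\beta^2f_a^b\de_a\de_b\phi\,dV-\int\de_a\phi\,\de_a(\beta^2)\,dx\\
&=-\int\beta^2\big(f_a^b\sqrt{\det g}-\delta_{ab}\big)\de_a\de_b\phi\,dx .
\end{align*}
Orthonormality gives $f_a^b+f_b^a-2\delta_{ab}=-h_{ab}+O(|f-\de|^2+|h|^2)$. So the last integral is $\approx\frac12\la Lh,\phi\ra$.

The second term of \eqref{Bpsi} differs from $-\int(k_{ab}-k_{cc}\delta_{ab})v^a\de_b\phi\,dx$ by at most
\[
C\int|\de\phi|\Big(\beta|k|\,(\dev\Theta+|h|)+(1-\beta)^2|k|\Big).
\]
The first part is $\approx0$ by \eqref{tail}. By Lemma \ref{morrey}(i) and \eqref{adams}, the second part is at most $C\int(|d\beta|^2+|x|^{-2}(1-\beta)^2)$ over a slightly larger annulus, which is also $\approx0$. Letting $i\to\infty$ proves the first assertion.

Now apply \eqref{W} to $\psi_i^0$ with the weight $\phi_r-\phi'_{r'}$, where $\phi'$ is a second cutoff. By \eqref{tail}, the left side is $O(\mathsf t(c\min(r,r')))$. Hence $E_\phi(r)+v\cdot P_\phi(r)$ has a finite limit that is independent of $\phi$. This holds for every unit vector $v$.
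\end{proof}

\begin{lma}[Hardy inequality]\label{hardy}
If a spinor $\xi$ for $g_i$ vanishes for $|x|\ge R_i/2$, then
\[
\int_{|x|>R_0}|x|^{-2}|\xi|^2\le C\int_{|x|>R_0}|\hn\xi|^2 .
\]
\end{lma}

\begin{proof}
Let $t=|x|-R_0$. The vector field $t|x|^{-3}x$ vanishes on the inner boundary, and its Euclidean divergence is at least $|x|^{-2}$. By \eqref{KID},
\[
\int\frac{|\xi|^2}{|x|^2}\le C\int\frac t{|x|^2}\big(|\xi||\hn\xi|+|k||\xi|^2\big).
\]
Apply Lemma \ref{morrey}(ii) on a Whitney family of balls $B_{t/2}(x)$ and sum. This bounds the last term by $C\e_0^{1/2}\int|x|^{-2}(t^2|\hn\xi|^2+|\xi|^2)$. The terms with $|\xi|^2$ can now be absorbed.
\end{proof}

We are now in a position to solve the Witten equation approximately. As in the approach of Bartnik-Chru\'sciel \cite{BC}, the other ends enter only through completeness.

\begin{proof}[Proof of Theorem \ref{main}]
Fix a large $r$ and put $\lambda=r^{-1/2}$. Let $\Upsilon_i=\hD\psi^0_i$ for $|x|<R_i$ and $\Upsilon_i=0$ elsewhere. Solve
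\[
(\hD+\lambda I)\xi_i=-\Upsilon_i
\]
on $(M,g_i,k_i)$, and put $\psi_i=\psi_i^0+\xi_i$. By \eqref{res}, $\lambda\|\xi_i\|\le C$. Wherever $\psi_i$ is defined,
\begin{equation}\label{eqpsi}
\hD\psi_i=-\lambda I\xi_i .
\end{equation}

Since $g$ is complete, there are compactly supported Lipschitz functions $0\le\zeta\le1$, depending on $r$, with $|\nabla\zeta|\le C/r$. We choose them so that $\zeta^2=\phi_r$ on the end for a fixed cutoff $\phi$, and so that the sets $\{\zeta=1\}$ exhaust $M$ as $r\to\infty$. For fixed $r$, the functions $|\psi_i|$ are bounded in $L^{2n/(n-2)}_\loc$ by \eqref{cacc}. Thus (c2) gives $\int\zeta^2(|J_i|-\mu_i)_+|\psi_i|^2\to0$. By the symmetry of $\BB=\BB_{\zeta^2}$,
\[
|\BB(\psi_i,\psi_i)-\BB(\psi_i^0,\psi_i^0)|=|\BB(\psi_i+\psi^0_i,\xi_i)|\le\frac C{r\lambda}\big(\|\zeta\hn\psi_i\|+1\big).
\]
Now let $r=r(i)\to\infty$ sufficiently slowly. Then \eqref{W}, \eqref{eqpsi} and Proposition \ref{bdry} give
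\begin{equation}\label{key}
(1-o(1))\|\zeta\hn\psi_i\|^2\le c_n(E+v\cdot P)+\lambda^2\|\xi_i\|^2+o(1).
\end{equation}

The right side is bounded, so $\hn(\zeta\xi_i)$ is bounded in $L^2$. Lemma \ref{hardy} yields
\begin{equation}\label{xib}
\int_{|x|>R_0}\zeta^2|x|^{-2}|\xi_i|^2\le C .
\end{equation}
Split the integral in \eqref{res} at a large radius $b$. Using \eqref{xib} inside and \eqref{tail} outside, we get for large $i$
\[
\lambda^2\|\xi_i\|^2\le\lambda\int|\Upsilon_i||\xi_i|\le C\lambda b+C\,\mathsf t(b)^{1/2}.
\]
Since $\lambda\to0$ and $b$ is arbitrary, $\lambda\|\xi_i\|\to0$. So \eqref{key} becomes
\begin{equation}\label{final}
\limsup_{i\to\infty}\|\zeta\hn\psi_i\|^2\le c_n(E+v\cdot P).
\end{equation}
Hence $E+v\cdot P\ge0$ for every unit vector $v$.
\end{proof}

\section{Rigidity under vanishing energy}

Suppose now that $E=0$, so that $P=0$. For each unit vector $v$, the spinors $\psi_i$ of the last proof satisfy $\hn\psi_i\to0$ in $L^2_\loc(M)$ by \eqref{final}. By \eqref{eqpsi} they also satisfy $|\hD\psi_i|\le|\psi_i|+2$.

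\subsection{Local bounds}
We first show that these spinors stay bounded on the arbitrary ends.

\begin{lma}\label{bounds}
For every compact $K\subset M$ there is $C_K$ such that
\[
\limsup_{i\to\infty}\|\psi_i\|_{L^p(K)}\le C_K\quad\text{for all }p<\infty .
\]
\end{lma}

\begin{proof}
Let $B_t$ be an $\e_0$-small coordinate ball. The vector field $(1-t^n|x|^{-n})x$ has divergence $n$ and vanishes on $\de B_t$. Cut it off inside $B_{t/2}$ and argue as in Lemma \ref{hardy}, now with the distance to $\de B_t$ as weight. This gives
\[
\int_{B_t}|\psi_i|^2\le C\int_{B_{t/2}}|\psi_i|^2+Ct^2\int_{B_t}|\hn\psi_i|^2 .
\]
By \eqref{xib}, $\psi_i$ is bounded in $L^2$ on some ball in $\mathcal E$. On a compact set, the radii of $\e_0$-small balls are bounded below for large $i$. Since $M$ is connected, iteration shows that $\psi_i$ is bounded in $L^2_\loc(M)$. By \eqref{cacc} it is bounded in $L^{2n/(n-2)}_\loc$.

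Let $U=1+|\psi_i|^2$. Locally $|D\psi_i|^2\le CU$ by (c3). The Lichnerowicz formula and \eqref{mR} give, for $\phi\ge0$,
\[
\int\la\nabla\phi,\nabla U\ra\le C\int\Big(\big(1+(|J_i|-\mu_i)_+\big)\phi+|\nabla\phi|\Big)U .
\]
Run Moser's iteration \cite[Section 8.5]{GT}. In any fixed number of steps, the term with $(|J_i|-\mu_i)_+$ is absorbed by the Sobolev inequality for large $i$, because of (c2). The product of the remaining constants is bounded independently of the number of steps.
\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
Write $\mathbf X^v=(|\psi_i|^2,X_{\psi_i})$ for the spinors belonging to $v$. Define
\[
(N_i^0,X_i^0)=\tfrac14(\mathbf X^{\ve_1}+\mathbf X^{-\ve_1}),\qquad
(N_i^a,X_i^a)=\tfrac14(\mathbf X^{\ve_a}-\mathbf X^{-\ve_a}).
\]
By \eqref{KID} and Lemma \ref{bounds}, for $0\le A\le n$,
\begin{equation}\label{par}
dN_i^A+k_i(X_i^A,\cdot)\to0,\qquad\nabla X_i^A+N_i^Ak_i\to0\qquad\text{in }L^{3/2}_\loc .
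\end{equation}
Hence the differentials of $\la X_i^A,X_i^B\ra-N_i^AN_i^B$ tend to zero in $L^1_\loc$. Along a subsequence these functions converge to constants. By \eqref{tail} and \eqref{xib}, the mean of $|\xi_i|^2+(\dev\Theta_i)^2$ over $\{b<|x|<2b\}$ is at most $Cb^{2-n}$ for large $i$. So $\psi_i$ is close to $\pm(1+v)$ on most of this annulus. Letting $b\to\infty$, we see that the constants are $\eta^{AB}$.

By \eqref{par} and (c3), the curl of $X_i^A$ tends to zero and its divergence is bounded in $L^{3/2}_\loc$. Both are bounded in $W^{-1,p}_\loc$ for every $p<\infty$, so both are precompact in $H^{-1}_\loc$. Pass to a subsequence with a weak limit $X^A$. The div-curl lemma \cite[Chapter 5]{Ev} gives $|X_i^A|^2\rightharpoonup|X^A|^2$, so the convergence is strong. We have $N_i^0\ge0$ and $(N_i^0)^2-|X_i^0|^2\to1$. It follows that $N_i^0$, and then every $N_i^A$, converges strongly as well. By Lemma \ref{bounds}, the convergence holds in every $L^p_\loc$, $p<\infty$, and the limits are locally bounded.

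The $1$-forms $X^A$ are closed. So on the universal cover $\tilde M$ there is a locally Lipschitz map $\Xi:\tilde M\to\R^{1+n}$ with $d\Xi^A=-X^A$. Almost everywhere, the vectors $(N^A,X^A)$ form a Lorentz orthonormal basis of $\R\oplus TM$. Consequently $\Xi^*\eta=g$, and $\mathbf n=(N^A)$ is the future unit normal. Since $k_i\rightharpoonup k$ in $L^{3/2}_\loc$, \eqref{par} gives
\begin{equation}\label{GW}
d\mathbf n=d\Xi\circ k,\qquad\Delta_g\Xi=(\tr k)\,\mathbf n\in L^\infty_\loc .
\end{equation}

We claim that
\begin{equation}\label{infiso}
\frac{\eta\big(\Xi(p)-\Xi(q),\,\Xi(p)-\Xi(q)\big)}{d_g(p,q)^2}\to1
\end{equation}
as distinct points $p,q$ tend to a given point. Rescale $\Xi$ around $p$ by $d_g(p,q)$. A subsequence converges to a Lipschitz map on Euclidean $\R^n$, which is harmonic by \eqref{GW} and hence affine. The coefficients of $\Delta_g$ converge uniformly, so Caccioppoli's inequality shows that the gradients converge in $L^2_\loc$. The affine map is therefore isometric, which proves \eqref{infiso}.

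Let $y=(\Xi^1,\dots,\Xi^n)$. By \eqref{infiso} and invariance of domain, $y$ is a locally bi-Lipschitz local homeomorphism that does not shorten curves. Since $\tilde M$ is complete, $y$ is a covering of $\R^n$, and thus a homeomorphism. In particular $\tilde M$ has one end. Each lift of the simply connected end $\mathcal E$ is an end of $\tilde M$, so $\tilde M=M$.

Thus $\Xi(M)$ is the graph of a function $u$ on $\R^n$. Since $\mathbf n$ is locally bounded, $|\de u|$ is locally bounded away from $1$. The first equation in \eqref{GW} says that $k$ is the second fundamental form. The time component of the second equation reads
\[
\Div\big(\de u/\sqrt{1-|\de u|^2}\big)=(\tr k)\circ y^{-1}\in L^\infty_\loc .
\]
Elliptic regularity gives $u\in W^{2,p}_\loc$ for all $p<\infty$. \qed

\section{Limits of the dominant energy condition}

\subsection{Initial data sets}

\begin{proof}[Proof of Theorem \ref{closure}]
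The $L^{3/2}_\loc$ bound was noted after Lemma \ref{morrey}. Assume that $k_i\rightharpoonup k$. By a partition of unity it suffices to prove \eqref{wdec} on a small coordinate ball $U$. We extend the data from a neighborhood of $\bar U$ to complete smooth data on $\R^n$.

\medskip\noindent
{\bf Step 1.} \emph{Convergence of the connections.}
Cover $U$ by balls of a small radius $\ell$. Around each center use affine coordinates in which $g$ equals $\delta$ at the center, and apply Proposition \ref{frame} to $(g_i,k_i)$ at scale $C\ell$. The functional $h\mapsto\la Lh,\rho\ra$ vanishes on affine $h$. So $\mathsf e\le C\ell^2$ for $i\ge i(\ell)$. The frame attached to the affine coordinates differs from the frame $e_a$ by $O(\ell)$, which does not affect \eqref{fe} at this order.

Apply Lemma \ref{patch}, and let $\ell\to0$ slowly with $i$. We obtain weighted frames $\Theta_i=\beta_i\Phi_i$ on $U$ and measurable signs $s_i$ with
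\[
\int_U|\nabla\Theta_i|^2+\beta_i^2|k_i|^2\le C,\qquad s_i\Theta_i\to1\ \text{ in }L^2 .
\]
Thus $d\beta_i\rightharpoonup0$ and $\beta_ik_i\rightharpoonup k$ in $L^2$. In particular $k\in L^2(U)$.

Let $\theta_i$ be the coframe of $\Phi_i$ and $\omega_i$ its connection matrix. Then $\beta_i\theta_i$ converges in $L^2$ to the coframe $\theta$ of $g$, and
\[
d(\beta_i\theta_i)=d\beta_i\wedge\theta_i-\beta_i\omega_i\wedge\theta_i .
\]
So any weak limit $\omega$ of $\beta_i\omega_i$ is skew and satisfies $d\theta=-\omega\wedge\theta$. It is therefore the Levi-Civita connection of $g$. Consequently, for $\psi\in C_c^\infty(U,\CC)$,
\begin{equation}\label{weak}
s_i\hn(\Theta_i\psi)\rightharpoonup\hn\psi\quad\text{in }L^2 .
\end{equation}
Here the left side refers to $(g_i,k_i)$ and the right side to $(g,k)$.

\medskip\noindent
{\bf Step 2.} \emph{Correction of the test spinor.}
Put
\[
\Upsilon_i=s_i(\hD+I)\psi-(\hD_i+I)(\Theta_i\psi).
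\]
This has fixed compact support in $U$, and $s_i\Upsilon_i\rightharpoonup0$ by \eqref{weak}. Solve $(\hD_i+I)\xi_i=\Upsilon_i$. By \eqref{res} and \eqref{cacc}, $\nabla\xi_i$ and $\hn\xi_i$ are bounded in $L^2_\loc(U)$, and $\xi_i$ is bounded in $L^{2n/(n-2)}_\loc(U)$.

For constant $a\in\CC$, the functions $\la\xi_i,\Theta_ia\ra$ are bounded in $W^{1,1}_\loc$. Hence $s_i\xi_i$ is precompact in $L^2_\loc(U)$, and \eqref{res} gives $\|\xi_i\|^2=\int\la\Upsilon_i,I\xi_i\ra\to0$. Moreover
\[
\la\sigma\hn\xi_i,\Theta_ia\ra=d\la\sigma\xi_i,\Theta_ia\ra-\la\sigma\xi_i,\hn(\Theta_ia)\ra\to0
\]
as distributions, so $s_i\hn\xi_i\rightharpoonup0$ in $L^2_\loc(U)$.

Let $\psi_i=\Theta_i\psi+\chi\xi_i$, where $\chi\in C_c^\infty(U)$ equals $1$ on the support of $\psi$. Then $s_i\hn\psi_i\rightharpoonup\hn\psi$ weakly and $s_i\hD_i\psi_i\to\hD\psi$ strongly in $L^2$. By \eqref{W} and (c2),
\[
\|\hn\psi\|^2\le\liminf\|\hn\psi_i\|^2\le\lim\|\hD_i\psi_i\|^2=\|\hD\psi\|^2 .
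\]
Take $\psi=w(1+v)$, so that $|\psi|^2=2w^2$ and $X_\psi=2w^2v$. By \eqref{W}, which extends to $k\in L^2$ by density, $\|\hD\psi\|^2-\|\hn\psi\|^2$ is half the left side of \eqref{wdec}.
\end{proof}

\begin{rem}\label{sharp}
Without (c3) the theorem fails even for vacuum data, as a corrugation in the style of Nash shows. Given a smooth function $A(x_2)$, define $b(x_2)$ by $b\fint_0^{2\pi}\cosh(A\sin y)\,dy=1$. Map $\R^n$ to Minkowski space by
\[
t=\frac bj\int_{\pi/2}^{jx_1}\sinh(A\sin y)\,dy,\qquad z_1=\frac bj\int_0^{jx_1}\cosh(A\sin y)\,dy,
\]
and $z_a=x_a$ for $a\ge2$. The induced metrics converge locally uniformly to $b^2dx_1^2+dx_2^2+\dots+dx_n^2$. The second fundamental forms are $O(j)$ and change sign under $x_1\mapsto x_1+\pi/j$, so they tend to $0$ as distributions. The limit has $\mu=-b''/b$, which is negative at a positive nondegenerate maximum of $A$.
\end{rem}

\subsection{Maximal foliations}
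To apply Theorem \ref{closure} in a spacetime we need slices that satisfy (c3). To identify the limit of their second fundamental forms we need a whole foliation. Let $\alpha\in(0,1)$, $\gamma=\alpha/4$ and $Q=[-3,3]\times\bar B_2$.

\begin{prop}\label{fol}
Let $\bg$ be a smooth Lorentzian metric on $Q$ satisfying the DEC, with $\|\bg-\eta\|_{C^{0,\alpha}}\le\e\le\e_0(n,\alpha)$. Then there is a smooth family of functions $u_s$ on $\bar B_1$, $0\le s\le1$, whose graphs are spacelike with $\tr k=0$, such that $u_s=u_0+s$ on $\de B_1$ and
\[
\|u_s-s\|_{C^{1,\gamma}(\bar B_1)}\le C\e^{1/2},\qquad|\de_su_s-1|\le C\e .
\]
\end{prop}

\begin{proof}
{\bf Step 1.} \emph{The first leaf.}
We follow the freezing argument of Giaquinta-Giusti \cite{GG}. Write the volume of a spacelike graph as $\int\mathcal V(u,x,\de u)\,dx$. Fix a small $\theta>0$ and assume $\e\le\theta^4$. Cut off $1-\mathcal V(t,x,p)-\frac12|p|^2$ between $|p|=\theta$ and $|p|=2\theta$, and truncate $t$ outside $[-2,2]$. The resulting function $\mathcal R$ satisfies $|\de_p^2\mathcal R|\le C\theta^2$ and $|\mathcal R|\le C\e+C\theta^2|p|^2$, and
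\[
|\mathcal R(t,x,p)-\mathcal R(t',x',p)|\le C\e\min\big(1,|(t,x)-(t',x')|^\alpha\big).
\]
On graphs of slope at most $\theta$ and height at most $2$, the functional $\mathcal F(u)=\int\frac12|\de u|^2+\mathcal R(u,x,\de u)$ is a constant minus the volume.

Let $\Omega$ have diameter at most $2r$, and let $w$ be the harmonic function on $\Omega$ with the boundary values of $u$. If $\mathcal F(u)\le\mathcal F(w)$ on $\Omega$, then freezing $(t,x)$ and expanding in $p$ gives, for all constants $p_0$ and $t_0$,
\begin{multline}\label{comp}
\int_\Omega|\de(u-w)|^2\le C\theta^2\int_\Omega|\de u-p_0|^2\\
+C\e\int_\Omega\min\big(1,(r+|u-t_0|+|w-t_0|)^\alpha\big).
\end{multline}

Let $u_0$ minimize $\mathcal F$ in $H^1_0(B_2)$. Then $\int|\de u_0|^2\le C\e$. Let $\mathcal O(r)$ be the mean square oscillation of $\de u_0$ on an interior ball of radius $r$, and let $m(r)$ be the mean of the last integrand in \eqref{comp}. For $\vartheta<1/2$, \eqref{comp} gives
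\[
\mathcal O(\vartheta r)\le C(\vartheta^2+\theta^2\vartheta^{-n})\,\mathcal O(r)+C\vartheta^{-n}\e\,m(r).
\]
Choose $\vartheta$ and then $\theta$ small. Iterating with $m\le1$ gives $\mathcal O(r)\le C\e$. So the means of $\de u_0$ grow at most logarithmically, and $m(r)\le Cr^{\alpha/2}$ by the Poincar\'e inequality. A second iteration gives $\mathcal O(r)\le C\e r^{2\gamma}$. Thus $\|u_0\|_{C^{1,\gamma}(B_{3/2})}\le C\e^{1/2}$. On $B_{3/2}$ the function $u_0$ therefore solves the equation $\tr k=0$, and it is smooth.

We continue in $s$. Put $\mathsf d=K\e^{1/2}$ with $K$ large. Suppose that the family exists on $[0,s^*]$, where $s^*\le1$, with $\|u_s-s\|_{C^{1,\gamma}}\le\mathsf d$.

\medskip\noindent
{\bf Step 2.} \emph{The lapse.}
The induced metrics satisfy $\|g_s-\delta\|_{C^{0,\gamma}}\le C\mathsf d^2$, and $\kappa=0$. Let $\nu$ be the future unit normal. The linearization of $\tr k$ under normal variations is $\Delta-V$, where $V=|k|^2+\mathbf{Ric}(\nu,\nu)$. By the DEC, all components of $\mathbf G$ in an adapted orthonormal frame are bounded by $\mu$. So $|V|\le C\mm$.

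Let $t(y)=1-|y|$. By \cite[Theorem 3.3]{GrW}, the Dirichlet Green function of $g_s$ satisfies
\[
\Gamma(x,y)\le C\min\big(|x-y|^{2-n},\,t(y)|x-y|^{1-n}\big).
\]
Apply Lemma \ref{morrey}(iii) on dyadic balls near $x$ and on Whitney balls elsewhere. This gives
\[
\int\Gamma(x,y)|V(y)|\,dy\le C\mathsf d^2\Big(1+\int_{B_1}t(y)^{\gamma-1}|x-y|^{1-n}dy\Big)\le C\mathsf d^2 .
\]
So the Dirichlet problem for $\Delta-V$ is uniquely solvable, and the family extends past $s^*$ by the implicit function theorem. The lapse $\mathcal N=-\bg(\de_t,\nu)\,\de_su_s$ solves $\Delta\mathcal N=V\mathcal N$ with boundary values $1+O(\mathsf d^2)$. Hence
\begin{equation}\label{lapse}
|\mathcal N-1|+|\de_su_s-1|\le C\mathsf d^2 .
\end{equation}

\medskip\noindent
{\bf Step 3.} \emph{Improvement of the bound.}
By \eqref{lapse} the leaves form a foliation, and $\nu$ is divergence free. The divergence theorem and the reverse Cauchy-Schwarz inequality show that each leaf maximizes volume among spacelike graphs that have the same boundary and lie in the foliated region.

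Let $\Omega=B_1\cap B_r(x)$ with $x\in\bar B_1$ and $r\le2$. Let $w$ be the harmonic function on $\Omega$ with the boundary values of a leaf $u_{s'}$. Comparison with an affine function gives $|w-u_{s'}|\le\varrho:=C\mathsf d\,r^{1+\gamma}$. Since $\Omega$ is convex, we also have $|\de w|\le C\mathsf d$. To see this, place a boundary point at the origin with $\Omega\subset\{y_n>0\}$, and use the superharmonic barrier $|y|^{1+\gamma}+C\big((2r)^\gamma y_n-y_n^{1+\gamma}\big)$.

So \eqref{comp} applies if $\varrho\le s'\le s^*-\varrho$. By Step 1 it also applies if $s'=0$. Every $s\in[0,s^*]$ is within $2\varrho$ of such an $s'$, and $|u_s-u_{s'}-(s-s')|\le C\mathsf d^2\varrho$ by \eqref{lapse}. Put $\tilde w=w+s-s'$. By \eqref{comp} and the Poincar\'e inequality,
\[
\Big(\fint_\Omega|u_s-\tilde w|^2\Big)^{1/2}\le C\big(\theta\mathsf d+\e^{1/2}+\mathsf d^3\big)r^{1+\gamma}.
\]
Here $\tilde w$ is harmonic and equals $u_0+s$ on $\de B_1\cap B_r(x)$. Subtract from both functions the harmonic extension of $u_0+s$ from $\de B_1$. Campanato's iteration, with the interior and boundary $C^2$ estimates for harmonic functions, then gives
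\[
\|u_s-s\|_{C^{1,\gamma}(\bar B_1)}\le C\big(\theta\mathsf d+\e^{1/2}+\mathsf d^3\big)\le\mathsf d/2,
\]
provided $\theta$ is small, $K$ is large, and then $\e$ is small. The set of admissible $s^*$ is therefore open. It is closed by the Schauder estimates for the smooth metric $\bg$.
\end{proof}

\subsection{Proof of Theorem \ref{spacetime}}
We may assume $\alpha<1$. Fix a point and a unit timelike vector there. Take normal coordinates $(t,x)$ of $\bg$ in which this vector is $\de_t$, and dilate by a large factor $1/\ell$. With $\e=C\ell^2$ we have $\|\bg-\eta\|_{C^3(Q)}\le\e$, and $\|\bg_i-\eta\|_{C^{0,\alpha}(Q)}\le\e$ for large $i$. Fix a Euclidean unit vector $v\in\R^n$ and a nonzero $w\in C_c^\infty(B_{1/2})$. Constants below do not depend on $\ell$ or $i$.

\medskip\noindent
{\bf Step 1.} \emph{The limit foliation.}
Let $u_{i,s}$ be the foliations of Proposition \ref{fol} for $\bg_i$. A subsequence converges in $C^1$, uniformly in $s$, to functions $u_s$. They are Lipschitz in $s$, with $|\de_su_s-1|\le C\e$. The maximizing properties pass to the limit, so for $0\le s<1$ the graph of $u_s$ is smooth over $B_1$ and has $\tr k=0$ for $\bg$.

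The function $u_0$ minimizes the functional $\mathcal F$ of $\bg$ in $H_0^1(B_2)$. Since $\bg$ is $\e$-close to $\eta$ in $C^1$, comparison with $0$ gives $\|u_0\|_{H^1}\le C\e$. The equation $\tr k=0$ has the form $a^{bc}\de_b\de_cu=O(\e)$, with uniformly elliptic H\"older coefficients. Interior estimates give $|u_0|\le C\e$ on $B_1$. The maximum principle then gives $|u_s-s|\le C\e$. By the Schauder estimates, on $\Omega=B_{3/4}$,
\begin{equation}\label{small}
\|g_s-\delta\|_{C^1}+|k_s|\le C\e,
\end{equation}
and $s\mapsto u_s$ is Lipschitz with values in $C^2(\bar\Omega)$.

\medskip\noindent
{\bf Step 2.} \emph{Comparison of the second fundamental forms.}
Let $f\in C_c^\infty(\Omega)$, and let $\Delta_0$ be the Euclidean Laplacian. For any one of our foliations, including the limit, put
\[
\mathcal D(s)=\min_{z\in H^1_0(\Omega)}\ \int_\Omega\tfrac12|dz|^2_{g_s}dV_{g_s}+\int_\Omega z\,\Delta_0f\,dx .
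\]
Since $\|g_s-\delta\|_{C^{0,\gamma}}\le C\e$, the minimizer satisfies $\|z-f\|_{C^1(\bar\Omega)}\le C\e$. Let $T=\frac12|dz|^2g_s-dz\otimes dz$, and let $T_f$ be the Euclidean tensor formed in the same way from $f$. We have $\de_sg_s=2\mathcal Nk+\mathcal L_Yg_s$, where $\mathcal N=1+O(\e)$ and the shift is
\[
Y_a=(\bg_{0a}+\bg_{00}\de_au_s)\,\de_su_s=\bg_{0a}-\de_au_s+O(\e^{3/2})=O(\e^{1/2}).
\]
Also $\int_\Omega|k|\le C\e^{1/2}$, by Lemma \ref{morrey}(i) or \eqref{small}. Using $\Div T=-(\Delta z)\,dz$, we find for almost every $s$
\begin{align*}
\mathcal D'(s)&=\int_\Omega\la T,\mathcal Nk+\nabla Y\ra\,dV\\
&=\int_\Omega\la T_f,k\ra+(\Delta_0f)(\bg_{0a}-\de_au_s)\de_af\,dx+O(\e^{3/2}).
\end{align*}
The boundary term is part of the error, because $|dz|\le C\e$ on $\de\Omega$.

Both $\mathcal D(s)$ and $\bg_{0a}-\de_au_s$ converge as $i\to\infty$. Integration in $s$ gives
\[
\limsup_{i\to\infty}\Big|\int_{1/4}^{3/4}\!\!\int_\Omega\la T_f,k_{i,s}-k_s\ra\,dx\,ds\Big|\le C\e^{3/2}.
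\]
Use this with $f=w^2\pm f_1$, where $\de f_1=v$ on $B_{1/2}$, and subtract. The Euclidean traces of $k_{i,s}$ and $k_s$ are $O(\e^{3/2})$ in $L^1$. So there are $s_i\in[1/4,3/4]$ with
\begin{equation}\label{pick}
\int(k_{i,s_i}-k_{s_i})(\de w^2,v)\,dx\ge-C\e^{3/2}.
\end{equation}

\medskip\noindent
{\bf Step 3.} \emph{Conclusion.}
Along a subsequence, $s_i\to s$ and $k_{i,s_i}\rightharpoonup k'$ in $L^{3/2}(\Omega)$. Then $\tr_{g_s}k'=0$ and $\|k'\|_{L^1}\le C\e^{1/2}$. By Theorem \ref{closure}, $(g_s,k')$ satisfies \eqref{wdec} for the unit vector field $\tilde v=v/|v|_{g_s}$. Let $\mu$ and $J$ belong to the smooth data $(g_s,k_s)$. Subtracting this inequality, and using \eqref{small} and \eqref{pick}, we obtain
\begin{align*}
2\int w^2\big(\mu+J(\tilde v)\big)dV
&\ge\int w^2\big(|k'|^2-|k_s|^2\big)+2\la k'-k_s,\nabla(w^2\tilde v)\ra\,dV\\
&\ge-C\e^{3/2}.
\end{align*}
By the Gauss-Codazzi equations,
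\[
\mu+J(\tilde v)=\ell^2\big(\mathbf G(\de_t,\de_t+v)+o(1)\big)\quad\text{as }\ell\to0,
\]
where $\mathbf G$ is the Einstein tensor of the original metric at the chosen point. Since $\e^{3/2}=O(\ell^3)$, we conclude that $\mathbf G(\de_t,\de_t+v)\ge0$. The point, the timelike vector and $v$ were arbitrary, so $\bg$ satisfies the DEC. \qed

\end{document}
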